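\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}

\title{Lattice points in algebraic ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

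\maketitle

\begin{abstract}
We show that the number of integer points in a $d$-dimensional ellipsoid of radius $R$ differs from the volume by $O(R^{d/2+\sqrt{2d}})$, provided the coefficients are algebraic numbers satisfying no relation of small degree. The exponent is asymptotically optimal as $d$ grows. The proof uses the subspace theorem to bound theta sums at every point of a very long interval.
\end{abstract}

\section*{Introduction}

In 1928, Vojt\v{e}ch Jarn\'ik \cite{jarnik} discovered that counting integer points in a typical ellipsoid produces an error no larger than about the square root of the volume. Let $Q(x)=x\cdot Ax$ be a positive definite quadratic form on $\R^d$, $d\geq2$, with symmetric matrix $A=(a_{ij})$, and for $\xi\in\R^d$ put
\[
\Delta_Q(R,\xi)=\#\{x\in\Z^d\ ;\ Q(x-\xi)\leq R^2\}-\Vol\{x\in\R^d\ ;\ Q(x)\leq R^2\}.
\]
The lattice point problem for $Q$ is to find the infimum $\beta(Q)$ of the exponents $\beta$ such that $\Delta_Q(R,0)=O(R^\beta)$. Landau \cite{landau} showed that $\beta(Q)\geq\frac{d-1}{2}$ for every $Q$. For $d\geq5$ one has $\beta(Q)\leq d-2$ by a theorem of G\"otze \cite{gotze}, with equality for rational forms. Jarn\'ik's result is that $\beta(Q)\leq d/2$ for almost every diagonal form in $d\geq 4$ variables, and by \cite{schmidt-metric} the same holds for almost every form.

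Since Roth's theorem, one expects algebraic numbers to share the diophantine exponents of random numbers unless some algebraic relation prevents it. For ellipsoids, the known results are far from this expectation. The bounds for diophantine forms due to Bentkus and G\"otze \cite{bentkus-gotze} and to Buterus, G\"otze, Hille and Margulis \cite{bghm} lower the exponent $d-2$ by a bounded amount. The smallest exponents for algebraic forms that we know of come from the work of Divi\v{s} and Nov\'ak \cite{divis-novak} on sums $\alpha_1Q_1+\dots+\alpha_sQ_s$, where the $Q_i$ are rational forms in disjoint sets of variables. If the $\alpha_i$ are algebraic and linearly independent over $\Q$, and each $Q_i$ has at least $2s$ variables, then $\beta(Q)=d-2s$. This is never less than $d-\sqrt{2d}$. In this paper we show that for algebraic forms in general position, $\beta(Q)$ is asymptotic to $d/2$, as it is for random forms.

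\bigskip

To state the result, set $D=(20d)^{7d^2}$. We call $Q$, or $A$, \emph{generic algebraic} if the real numbers $a_{ij}$, $i\leq j$, are algebraic and do not form a zero of any non-zero polynomial of degree at most $D$ with rational coefficients. These forms are dense, and they are easy to write down, see \S\ref{examples}.

\begin{theorem}[Lattice points in algebraic ellipsoids]\label{main}
Let $Q$ be a generic algebraic positive definite form in $d\geq2$ variables. Then, uniformly in $\xi\in\R^d$ and $R\geq1$,
\[
\Delta_Q(R,\xi)=O\big(R^{\frac d2+\sqrt{2d}}\big).
\]
In particular $\frac{d-1}{2}\leq\beta(Q)\leq\frac d2+\sqrt{2d}$.
\end{theorem}

The exponent is below $d-2$ for $d\geq15$, and below $d-\sqrt{2d}$ for $d\geq33$. The theorem determines $\beta(Q)$ to first order in $d$ only: we do not reach Jarn\'ik's exponent $d/2$ in any fixed dimension. The implied constant is ineffective.

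Theorem \ref{main} is a consequence of a pointwise estimate for the theta sums
\[
\theta_{R,\xi}(t)=\sum_{x\in\Z^d}e^{-\pi Q(x-\xi)/R^2}\,e^{\pi i tQ(x-\xi)},
\]
for which the trivial bound is $O(R^d)$.

\begin{theorem}[Cancellation in theta sums]\label{theta}
Let $Q$ be as in Theorem \ref{main} and let $\sigma\geq1$. Then, uniformly in $\xi\in\R^d$, $R\geq1$ and $R^{-1}\leq|t|\leq R^{\sigma-2}$,
\[
\theta_{R,\xi}(t)=O\big(R^{\frac d2+2\sqrt\sigma}\big).
\]
\end{theorem}

If the sum is large, there are many pairs of integer vectors $(x,y)$ such that $x$ is short and $y$ is close to $tAx$. Schmidt's subspace theorem \cite{schmidt-book} does not apply to this system of inequalities, since $t$ is an arbitrary real number that moves with $R$. We therefore collect several pairs in two matrices $X,Y$ and evaluate at $(X,Y)$ all polynomials of a fixed bidegree. When the degree in $X$ is a little larger than the degree in $Y$, a count of dimensions shows that most of these polynomials have very low degree along the lines $t\mapsto(X,Y+tAX)$. Their values are small whatever $t$ is, and this gives a system of linear inequalities with fixed algebraic coefficients.

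The use of filtered spaces of polynomials in this context goes back to Faltings and W\"ustholz \cite{fw}, see also \cite{ef,cz}. It normally leaves an unknown exceptional set. Here we can show that the exceptional set contains none of the relevant points. We use the description by Breuillard and de Saxc\'e \cite{bds} of the exceptional subspace in terms of a Harder--Narasimhan filtration, and their observation that this filtration depends only on the rational Zariski closure of the data. For generic algebraic $A$, it follows that the exceptional subspace is stable under a group that has a dense orbit.

\bigskip

Section \ref{sec-main} contains the proofs of Theorems \ref{main} and \ref{theta}, which pass through a lower bound for successive minima along a horocycle. In Section \ref{sec-diag} we adapt the method to the diagonal form $\sqrt2\,x_1^2+\sqrt3\,x_2^2+\sqrt5\,x_3^2+\cdots$, for which we get $\beta(Q)\leq(7d+2)/9$. Section \ref{sec-app} gives explicit examples and an application to the gaps between values of $Q$.

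Throughout, $|\cdot|$ is the Euclidean norm. Implied constants may depend on $Q$, on $\sigma$ and on any fixed polynomial or small parameter, but never on $R$, $t$ or $\xi$.

\section{The main result}\label{sec-main}

\subsection{Dynamical formulation}

For $R\geq1$ and $t\in\R$, consider the unimodular lattice
\[
\Lambda_{R,t}=\big\{\big(R^{-1}x,\ R(y-tAx)\big)\ ;\ x,y\in\Z^d\big\}\subset\R^{2d}.
\]
As $t$ varies it describes a horocycle in the space of lattices, and this horocycle is expanded when $R$ increases. We write $\lambda_1\leq\dots\leq\lambda_{2d}$ for the successive minima.

\begin{theorem}[Successive minima along the horocycle]\label{minima}
Let $A$ be generic algebraic and positive definite, and let $\sigma\geq1$. If $R$ is large enough, then for all $t$ with $R^{-1}\leq|t|\leq R^{\sigma-2}$ and all $k\in\{1,\dots,d\}$,
\[
\lambda_k(\Lambda_{R,t})\geq R^{-2\sqrt{\sigma/(kd)}}.
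\]
\end{theorem}

The other minima need no attention. Indeed, let $v,v'\in\Lambda_{R,t}$ correspond to $(x,y)$ and $(x',y')$. As $A$ is symmetric,
\begin{equation}\label{isotropy}
x\cdot y'-x'\cdot y=x\cdot(y'-tAx')-x'\cdot(y-tAx).
\end{equation}
This integer has absolute value at most $|v||v'|$. Hence the vectors of length less than $1$ span an isotropic subspace for a symplectic form, and $\lambda_{d+1}(\Lambda_{R,t})\geq1$.

\subsection{The subspace theorem in the presence of symmetries}

Let $\ell_1,\dots,\ell_h$ be linearly independent linear forms on $\R^h$ with real algebraic coefficients, and let $c_1,\dots,c_h\in\R$. For a subspace $W\leq\Q^h$ with real span $W_\R$, define
\[
\tau(W)=\max\Big\{-\sum_{j\in J}c_j\ ;\ (\ell_j|_{W_\R})_{j\in J}\text{ is a basis of }W_\R^*\Big\},
\]
so that $\tau(0)=0$. Our only deep input is the following form of Schmidt's theorem.

\begin{theorem}[Parametric subspace theorem]\label{subspace}
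Among the subspaces of $\Q^h$ at which $\tau$ is minimal, there is one, $W_0$, that contains all the others. For every $C>0$ and every large enough $R$, all vectors $v\in\Z^h$ such that $|\ell_j(v)|\leq CR^{c_j}$ for $j=1,\dots,h$ belong to $W_0$.
\end{theorem}

This is the case of a single algebraic matrix in \cite[Theorem 3, Proposition 1 and \S1.5]{bds}, see also \cite[Theorem 9.1]{fw}. In the language of \cite{bds}, $\tau$ is the expansion rate for the flow $\diag(e^{-c_js})$, and $W_0$ is the term of the Harder--Narasimhan filtration after which the slopes become positive.

Since $W_0$ is determined by $\tau$, it is stable under every symmetry of $\tau$. This principle was used in \cite{abrs} to compute almost sure exponents. We need it in the following form.

Let $V$ be a non-zero finite-dimensional $\Q$-vector space with a lattice $V_\Z$. Let $V_\R=E_0\supset E_1\supset\cdots$ be subspaces defined over $\overline\Q\cap\R$, equal to zero from some index on. The \emph{order} $e(\ell)$ of a non-zero linear form $\ell$ on $V_\R$ is the largest $i$ such that $\ell$ does not vanish on $E_i$. The \emph{mean order} is
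\[
\bar e=\frac1{\dim V}\sum_{i\geq1}\dim E_i.
\]

\begin{proposition}\label{equivariant}
Let $\Gamma$ be a subgroup of $\GL(V)$ such that
\begin{equation}\label{invariance}
\dim(\gamma W_\R\cap E_i)=\dim(W_\R\cap E_i)
\end{equation}
for all $\gamma\in\Gamma$, all $i$ and all rational subspaces $W\leq V$. Let $\sigma>0$ and $\kappa\in\R$. Suppose that, along a sequence $R\to\infty$, there are vectors $v_R\in V_\Z$ such that the orbit $\Gamma v_R$ spans $V$ and
\[
|\ell(v_R)|\ll_\ell R^{\kappa+\sigma e(\ell)}
\]
for every non-zero linear form $\ell$. Then $\kappa+\sigma\bar e\geq0$.
\end{proposition}

\begin{proof}
Identify $V_\Z$ with $\Z^h$. Choose a basis $\ell_1,\dots,\ell_h$ of linear forms with real algebraic coefficients such that, for each $i$, those of order less than $i$ span the annihilator of $E_i$. Put $c_j=\kappa+\sigma e(\ell_j)$.

On $W_\R$, the forms of order less than $i$ have rank $\dim W-\dim(W_\R\cap E_i)$. So a basis of $W_\R^*$ extracted from the $\ell_j$ contains at least $\dim(W_\R\cap E_i)$ forms of order at least $i$. Equality holds for all $i$ if the basis is chosen greedily, by increasing order. Therefore
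\[
\tau(W)=-\kappa\dim W-\sigma\sum_{i\geq1}\dim(W_\R\cap E_i).
\]
By \eqref{invariance} the function $\tau$ is $\Gamma$-invariant, hence so is $W_0$. Theorem \ref{subspace} gives $v_R\in W_0$ for large $R$, and as $\Gamma v_R$ spans $V$, we get $W_0=V$. Thus $-(\kappa+\sigma\bar e)\dim V=\tau(V)\leq\tau(0)=0$.
\end{proof}

\subsection{The variety of isotropic frames}

Fix an integer $n$ with $1\leq n\leq d$, and set
\[
N=dn,\qquad m=\tfrac12n(n-1)\leq\tfrac12N.
\]
Let $\cI$ be the set of pairs $(X,Y)$ of complex $d\times n$ matrices such that $X^TY$ is symmetric. It is defined by $m$ equations of bidegree $(1,1)$. Let $\cO=\bigoplus_{p,q}\cO_{p,q}$ be the quotient of $\Q[X,Y]$ by these equations, where $p$ is the degree in $X$ and $q$ the degree in $Y$, and let $h(p,q)=\dim\cO_{p,q}$. The group $G=\GL_d\times\GL_n$ acts on $\cI$ by
\[
(g,g')\cdot(X,Y)=\big(gXg'^{-1},\ (g^T)^{-1}Yg'^{-1}\big).
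\]

\begin{lemma}\label{frames}
The ring $\cO\otimes\C$ is a domain, so it is the coordinate ring of $\cI$. Its Hilbert series is
\begin{equation}\label{hilbert}
H(u,v)=\sum_{p,q\geq0}h(p,q)u^pv^q=\frac{(1-uv)^m}{(1-u)^N(1-v)^N}.
\end{equation}
If $(X,Y)\in\cI$ and $X^TY$ is invertible, the orbit of $(X,Y)$ under $G(\Q)$ is Zariski dense in $\cI$.
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_n\in\C^{2d}$ be the columns of $\binom XY$. The equations of $\cI$ are $\omega(w_i,w_j)=0$, $i<j$, for the standard symplectic form $\omega$. The locus in $\cI$ where the $w_i$ span a space of dimension $r$ fibres over an isotropic grassmannian. It is irreducible, of dimension
\[
r(2d-r)-\tfrac12r(r-1)+rn.
\]
When $r<n$ is replaced by $r+1$, this number increases by $2d+n-3r-1>0$, and for $r=n$ it equals $2N-m$. Every component of $\cI$ has dimension at least $2N-m$, so $\cI$ is irreducible of codimension $m$. The equations therefore form a regular sequence, which gives \eqref{hilbert}.

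A linear relation between the differentials of the equations is an antisymmetric matrix $(c_{ij})$ with $\sum_jc_{ij}w_j=0$ for all $i$. It is trivial when $r=n$. So $\cO\otimes\C$ is a generically reduced complete intersection. It is thus reduced, and hence a domain.

Suppose that $X^TY$ is invertible. Acting by $\GL_n(\C)$ we may assume that $X^TY=I_n$. Then $\C^d$ is the direct sum of the image of $X$ and the kernel of $Y^T$, and acting by $\GL_d(\C)$ we reach $X=Y=\binom{I_n}{0}$. So the non-empty open subset $\{\det X^TY\neq0\}$ of $\cI$ is a single $G(\C)$-orbit. Finally, $G(\Q)$ is Zariski dense in $G(\C)$.
\end{proof}

For a real symmetric matrix $A$, the maps $(X,Y)\mapsto(X,Y+tAX)$ preserve $\cI$. They are generated by the derivation $\partial_A$ of $\cO\otimes\R$ given by $\partial_AX=0$ and $\partial_AY=AX$. On $\cI$ we have
\begin{equation}\label{taylor}
f(X,Y+tAX)=\sum_{i\geq0}\frac{t^i}{i!}\,(\partial_A^if)(X,Y),
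\end{equation}
and $\partial_A$ changes the bidegree by $(1,-1)$.

Fix $(p,q)$ and let $V$ be the dual of $\cO_{p,q}$. A rational point $z$ of $\cI$ defines the vector $\ev_z\in V$, $f\mapsto f(z)$, and $G(\Q)$ acts on $V$ with $\gamma\,\ev_z=\ev_{\gamma z}$. Let $E_i(A)\subset V_\R$ be the annihilator of the kernel of $\partial_A^i$ in $\cO_{p,q}\otimes\R$. The linear forms on $V_\R$ are the elements $f$ of $\cO_{p,q}\otimes\R$, and the order of $f$ for this filtration is the largest $i$ such that $\partial_A^if\neq0$. Moreover $E_i(A)=0$ for $i>q$, and
\begin{equation}\label{rankbound}
\dim E_i(A)\leq h(p+i,q-i)\qquad(0\leq i\leq q),
\end{equation}
because $\dim E_i(A)$ is the rank of $\partial_A^i$.

\begin{lemma}\label{generic}
If $A$ is generic algebraic and $q\,h(p,q)\leq D$, then the subspaces $E_i(A)$ satisfy \eqref{invariance} for the action of $G(\Q)$.
\end{lemma}

\begin{proof}
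Let $W\leq V$ be rational and $i\leq q$. In rational bases, $E_i(A)$ is the column space of a matrix $M(A)$ with $h(p,q)$ rows, whose entries are rational polynomials of degree at most $q$ in the entries of $A$. Let $M_W(A)$ be obtained by adjoining to $M(A)$ a basis of $W$. Then
\[
\dim(W_\R\cap E_i(A))=\dim W+\rk M(A)-\rk M_W(A).
\]
The minors of both matrices are rational polynomials of degree at most $D$. Such a minor vanishes at a generic algebraic $A$ only if it is identically zero. So the left-hand side is the same for all generic algebraic matrices $A$.

Let $\gamma=(g,g')\in G(\Q)$. The matrix $A'=(g^T)^{-1}Ag^{-1}$ is again generic algebraic. The map $\gamma$ conjugates the flow attached to $A$ to the flow attached to $A'$, so $\gamma E_i(A)=E_i(A')$. Hence
\[
\dim(W_\R\cap E_i(A))=\dim(\gamma W_\R\cap E_i(A'))=\dim(\gamma W_\R\cap E_i(A)).\qedhere
\]
\end{proof}

\subsection{Choice of the bidegree}

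Raising $p-q$ makes the polynomials larger at the points we care about, but it lowers their mean order. The next lemma balances the two effects.

\begin{lemma}\label{bidegree}
Let $\sigma\geq1$ and suppose that $\eps=\sqrt{2\sigma/N}$ is at most $1$. There are integers $p,q\geq0$ such that $q\,h(p,q)\leq D$ and
\[
\psi(p,q):=p-q-\eps(p+q)+\frac{\sigma}{h(p,q)}\sum_{i=1}^qh(p+i,q-i)<0.
\]
\end{lemma}

\begin{proof}
Note that all $h(p,q)$ are positive, since $\cO$ is a domain. Put $\delta=\eps/\sqrt8$, so that
\[
\sigma=4N\delta^2,\qquad\delta^2\leq\tfrac18,\qquad2N\delta\geq\sqrt N.
\]
Let $a=20(1+\delta)$ and $b=20(1-\delta)$, and put $u=\frac a{1+a}$, $v=\frac b{1+b}$. Then $w:=\frac{uv}{1-uv}=\frac{ab}{41}$ is less than $10$. Choose $(p,q)$ at random, with probability $h(p,q)u^pv^q/H(u,v)$. The logarithmic derivatives of \eqref{hilbert} give $\E p=Na-mw$ and $\E q=Nb-mw$. Hence
\[
\E(p-q)=40N\delta,\qquad30N\leq\E(p+q)\leq40N.
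\]
The expectation of the last term of $\psi$ is
\[
\frac{\sigma}{H(u,v)}\sum_{i\geq1}\ \sum_{p\geq0,\,q\geq i}h(p+i,q-i)u^pv^q
\leq\sigma\sum_{i\geq1}\Big(\frac vu\Big)^i=\sigma\,\frac{b(1+a)}{a-b}\leq42N\delta,
\]
because $b(1+a)\leq420$ and $a-b=40\delta$. As $30\sqrt8>84$, we obtain
\begin{equation}\label{mean}
\E\psi<(40-84+42)N\delta\leq-\sqrt N.
\end{equation}

It remains to control the size of $(p,q)$. By \eqref{hilbert} again, the variance of $p+q$ is $N(a+a^2+b+b^2)-4m(w+w^2)\leq940N$. Since $N\geq2$, this gives $\E(p+q)^2\leq2100N^2$. Let $K=5000d^3$. We always have $\psi\geq-2(p+q)$. If $\psi$ were non-negative whenever $p+q\leq K$, then, as $N\leq d^2$,
\[
\E\psi\geq-\frac2K\,\E(p+q)^2\geq-\frac{4200N^2}{5000d^3}>-\sqrt N,
\]
contrary to \eqref{mean}. So $\psi(p,q)<0$ for some pair with $p+q\leq K$. For this pair, $q\,h(p,q)\leq(K+1)^{2N+1}\leq(20d)^{6d^2+3}\leq D$.
\end{proof}

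\subsection{Proof of Theorem \ref{minima}}

We first show that short vectors of $\Lambda_{R,t}$ produce a point of the dense orbit. This is where the positivity of $A$ is needed.

\begin{lemma}\label{nondegenerate}
Let $A$ be positive definite. There is $c=c(A)>0$ with the following property. Let $R\geq1$ and $|t|\geq R^{-1}$, and let $(x_1,y_1),\dots,(x_k,y_k)$, $k\geq1$, be linearly independent elements of $\Z^d\times\Z^d$ such that
\[
|x_j|\leq cR,\qquad|y_j-tAx_j|\leq cR^{-1}.
\]
Then the matrix $(x_i\cdot y_j)_{i,j}$ is symmetric, and its rank is greater than $k/2$.
\end{lemma}

\begin{proof}
Symmetry follows from \eqref{isotropy} if $2c^2<1$. Let $X,Y$ be the $d\times k$ matrices with columns $x_j,y_j$. Put $Z=Y-tAX$, $r=\rk X$ and $n=\rk Y^TX$.

Assume first that $|t|\geq1$. Let $S$ be the image of $X$. The subspace $S_0=S\cap\ker Y^T$ has dimension $r-n$. For $s\in S_0$ we have $t\,s^TAX=-s^TZ$, so that $|s^TAX|\ll c|s|R^{-1}$. Choose a $Q$-orthonormal basis of $S$ whose last $r-n$ vectors lie in $S_0$, and let $P$ be the $d\times r$ matrix that it forms. The entries of $P$ are bounded in terms of $A$, and $X=PX'$ with $X'=P^TAX$. The first $n$ rows of $X'$ are $O(cR)$ and the other $r-n$ rows are $O(cR^{-1})$.

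Pick $r$ independent rows of $X$, and complete them with $k-r$ rows of $Y$ to a non-singular $k\times k$ integer matrix. The rows of $AX$ are combinations of the chosen rows of $X$. So the determinant does not change if we replace the rows of $Y$ by the corresponding rows of $Z$, which are $O(cR^{-1})$. The chosen rows of $X$ form the product of a bounded $r\times r$ matrix by $X'$. Therefore
\[
1\leq|\det|\ll(cR)^n(cR^{-1})^{k-n}=c^kR^{2n-k}.
\]
If $c$ is small enough, this forces $2n>k$.

Now assume that $R^{-1}\leq|t|\leq1$, and put $R'=R|t|\geq1$. Then $|y_j|\ll cR'$ and $|x_j-t^{-1}A^{-1}y_j|\ll c/R'$. For small $c$, the first case applies to the pairs $(y_j,x_j)$, with $A^{-1},t^{-1},R'$ in place of $A,t,R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minima}]
Suppose that the inequality fails for some $k$, along a sequence $R\to\infty$, with $t$ depending on $R$. For large $R$, Lemma \ref{nondegenerate} applies to $k$ independent vectors realizing the first $k$ minima. Passing to a subsequence, we may assume that the rank $n$ of $(x_i\cdot y_j)$ is constant, with $k/2<n\leq k$.

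A symmetric matrix of rank $n$ has a non-singular principal submatrix of size $n$. Keeping only the corresponding $n$ pairs, we obtain an integer point $(X,Y)$ of $\cI$ such that $X^TY$ is invertible. Put $\eps=\sqrt{2\sigma/(nd)}$, which is less than $2\sqrt{\sigma/(kd)}$. The columns of $X$ have length at most $R^{1-\eps}$, and those of $Z=Y-tAX$ have length at most $R^{-1-\eps}$. Since $X$ is a non-zero integer matrix, $\eps\leq1$.

Take $(p,q)$ as in Lemma \ref{bidegree} and put $\kappa=p-q-\eps(p+q)$. Let $V$ be the dual of $\cO_{p,q}$, let $V_\Z$ be the lattice dual to a basis of monomials, and let $v_R=\ev_{(X,Y)}\in V_\Z$. By Lemma \ref{frames}, no non-zero element of $\cO_{p,q}$ vanishes on the $G(\Q)$-orbit of $(X,Y)$. In other words, the orbit of $v_R$ spans $V$.

Let $f\in\cO_{p,q}\otimes\R$ be non-zero. The polynomial $\partial_A^if$ has bidegree $(p+i,q-i)$, so
\[
|(\partial_A^if)(X,Z)|\ll R^{(1-\eps)(p+i)-(1+\eps)(q-i)}=R^{\kappa+2i}.
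\]
The point $(X,Z)$ lies in $\cI$ and $|t|R^2\leq R^\sigma$. So \eqref{taylor} yields
\[
|f(X,Y)|=|f(X,Z+tAX)|\ll\sum_{i\leq e(f)}|t|^iR^{\kappa+2i}\ll R^{\kappa+\sigma e(f)}.
\]
By Lemma \ref{generic}, all the assumptions of Proposition \ref{equivariant} hold, and thus $\kappa+\sigma\bar e\geq0$. But \eqref{rankbound} gives $\kappa+\sigma\bar e\leq\psi(p,q)<0$, a contradiction.
\end{proof}

\subsection{Theta sums and the counting theorem}

The passage from successive minima to lattice points is classical, compare \cite{gotze,bghm}. We give the proofs because we need them for a very long range of $t$. In the next two lemmas $Q$ is any positive definite form. For a lattice $\Lambda$, put $\alpha(\Lambda)=\prod_i\max\{1,\lambda_i(\Lambda)^{-1}\}$.

\begin{lemma}\label{weyl}
For all $R\geq1$, $t\in\R$ and $\xi\in\R^d$, we have $|\theta_{R,\xi}(t)|^2\ll R^d\alpha(\Lambda_{R,t})$.
\end{lemma}

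\begin{proof}
Expand $|\theta_{R,\xi}(t)|^2$ as a sum over pairs $(x'+x,x')$, and put $s=x'-\xi+\frac x2$. We get
\[
|\theta_{R,\xi}(t)|^2=\sum_{x\in\Z^d}e^{-\pi Q(x)/(2R^2)}\sum_{s\in\Z^d-\xi+x/2}e^{-2\pi Q(s)/R^2}e^{2\pi i\,s\cdot tAx}.
\]
Let $Q^*$ be the form with matrix $A^{-1}$. By Poisson summation, the inner sum is $\ll R^d\sum_{y\in\Z^d}e^{-\pi R^2Q^*(y-tAx)/2}$. So for some $c>0$ depending on $Q$,
\[
|\theta_{R,\xi}(t)|^2\ll R^d\sum_{v\in\Lambda_{R,t}}e^{-c|v|^2}.
\]
A lattice $\Lambda\subset\R^{2d}$ has $\ll\prod_i(1+r/\lambda_i)\leq(1+r)^{2d}\alpha(\Lambda)$ vectors of length at most $r$, and the lemma follows.
\end{proof}

\begin{lemma}\label{counting}
Let $\sigma>0$ and $\beta\geq d/2$. Suppose that $|\theta_{R,\xi}(t)|\ll R^\beta$ for all $\xi$, all large $R$ and all $t$ with $R^{-1}\leq|t|\leq R^{\sigma-2}$. Then for every $\eta>0$, uniformly in $\xi$ and $R\geq1$,
\[
|\Delta_Q(R,\xi)|\ll R^{\max\{\beta,\,d-\sigma\}+\eta}.
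\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large and $\eta\leq\sigma$. For $s\in\R$, let $\cN(s)$ be the number of $x\in\Z^d$ with $Q(x-\xi)\leq s$, and let $\cV(s)=\Vol\{Q\leq s\}$. For $z=R^{-2}-it$, put
\[
F(z)=\int_\R e^{-\pi zs}\,d(\cN-\cV)(s)=\theta_{R,\xi}(t)-(\det A)^{-1/2}z^{-d/2}.
\]
Trivially $|F(z)|\ll R^d$. Let $T=R^{\sigma-2}$. We claim that $|F(z)|\ll R^\beta$ for $|t|\leq T$. If $|t|\geq R^{-1}$, this follows from the assumption, since $|z|^{-d/2}\leq R^{d/2}$. If $|t|\leq R^{-1}$, then $\rho:=\operatorname{Re}(1/z)=(R|z|)^{-2}$ is at least $\frac14$, and Poisson summation gives
\[
|F(z)|\ll|z|^{-d/2}\sum_{y\in\Z^d\setminus\{0\}}e^{-\pi\rho\,Q^*(y)}\ll R^{d/2}\rho^{d/4}e^{-c\rho}\ll R^{d/2}.
\]
This proves the claim.

Let $L=R^\eta/T\leq R^2$ and fix an integer $j\geq d/\eta$. Let $\widetilde\cN(s)$ be the average of $\cN(s+u_1+\dots+u_j)$ over $u\in[0,L]^j$, and define $\widetilde\cV$ in the same way. Laplace inversion gives
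\[
(\widetilde\cN-\widetilde\cV)(s)=\frac1{2\pi i}\int_{\operatorname{Re}z=R^{-2}}F(z)\Big(\frac{e^{\pi zL}-1}{\pi zL}\Big)^je^{\pi zs}\,\frac{dz}z.
\]
The $j$-th power is $\ll\min\{1,(L|t|)^{-j}\}$. So for $s\leq R^2$,
\[
|(\widetilde\cN-\widetilde\cV)(s)|\ll R^\beta\int_{-T}^T\frac{dt}{|z|}+R^d(LT)^{-j}\ll R^\beta\log R.
\]
By monotonicity, $\widetilde\cN(R^2-jL)\leq\cN(R^2)\leq\widetilde\cN(R^2)$. Both $\widetilde\cV(R^2-jL)$ and $\widetilde\cV(R^2)$ are equal to $\cV(R^2)+O(LR^{d-2})$, and $LR^{d-2}=R^{d-\sigma+\eta}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{theta}]
Both statements are trivial for bounded $R$. Recall that $\lambda_{d+1}(\Lambda_{R,t})\geq1$, and note that $\sum_{k\leq d}k^{-1/2}\leq2\sqrt d-1$. For large $R$ and $R^{-1}\leq|t|\leq R^{\sigma-2}$, Theorem \ref{minima} thus gives $\alpha(\Lambda_{R,t})\leq R^{4\sqrt\sigma-2\sqrt{\sigma/d}}$. By Lemma \ref{weyl},
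\[
|\theta_{R,\xi}(t)|\ll R^{\frac d2+2\sqrt\sigma-\sqrt{\sigma/d}}.
\]
This proves Theorem \ref{theta}. For $\sigma=d/2$ the exponent is $\frac d2+\sqrt{2d}-\frac1{\sqrt2}$, and Lemma \ref{counting} with $\eta=1/\sqrt2$ gives Theorem \ref{main}.
\end{proof}

\section{A version for diagonal forms}\label{sec-diag}

A diagonal form is never generic in the above sense. The method still saves a positive proportion of the exponent, and for this it is enough to use square roots.

\begin{theorem}[Square roots of primes]\label{diagonal}
Let $p_1,\dots,p_d$ be distinct primes, $d\geq2$, and let $Q(x)=\sum_j\sqrt{p_j}\,x_j^2$. Then for every $\eta>0$, uniformly in $\xi\in\R^d$ and $R\geq1$,
\[
\Delta_Q(R,\xi)=O\big(R^{\frac{7d+2}9+\eta}\big).
\]
\end{theorem}

\begin{proof}
Write $a_j=\sqrt{p_j}$, and put $r=\lfloor\frac{d+1}3\rfloor$ and $\sigma=\frac{2r}3$. Let $R\geq2$ and $R^{-1}\leq|t|\leq R^{\sigma-2}$. The lattice $\Lambda_{R,t}$ is the orthogonal sum of $d$ unimodular planar lattices. Let $(R^{-1}x_j,Rz_j)$, with $z_j=y_j-ta_jx_j$, be a shortest non-zero vector in the $j$-th of them, and let $\mu_j$ be its length. By Minkowski's theorem $\mu_j<\sqrt2$. As $R\geq2$ and $R|t|a_j\geq\sqrt2$, both integers $x_j$ and $y_j$ are non-zero. The second minimum of a unimodular planar lattice is at least $1$, so $\alpha(\Lambda_{R,t})\ll(\mu_1\cdots\mu_d)^{-1}$. We claim that for large $R$,
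\begin{equation}\label{product}
\mu_1\cdots\mu_d\geq R^{-(d-2r)-\sigma-\eta}.
\end{equation}

Let $U_s$ be the $\Q$-span of the monomials $\prod_{j\notin J}X_j\prod_{j\in J}Y_j$, where $J$ runs over the subsets of $\{1,\dots,d\}$ of size $s$. The derivation $\partial_a=\sum_ja_jX_j\,\partial/\partial Y_j$ maps $U_s\otimes\R$ to $U_{s-1}\otimes\R$. Let $V$ be the dual of $U_r$, and let $E_i(a)\subset V_\R$ be the annihilator of $\ker\partial_a^i$. Since $2r\leq d-r+1$, the mean order satisfies
\[
\bar e\leq\binom dr^{-1}\sum_{i=1}^r\binom d{r-i}\leq\sum_{i\geq1}\Big(\frac r{d-r+1}\Big)^i\leq1.
\]

The group $\Gamma=\{\pm1\}^d$ acts on $V$ by changing the signs of the $Y_j$, and $\gamma E_i(a)=E_i(\gamma a)$, where $\gamma a=(\gamma_ja_j)_j$. The tuple $\gamma a$ is a Galois conjugate of $a$. Ranks are unchanged by Galois conjugation, so $E_i(a)$ and $E_i(\gamma a)$ meet any rational subspace in the same dimension. This gives \eqref{invariance}. The group $\Gamma$ acts on the monomials of $U_r$ by distinct characters, and none of these monomials vanishes at $(x,y)$. Hence the orbit of the integer vector $\ev_{(x,y)}$ spans $V$.

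If \eqref{product} fails, then for every non-zero $f\in U_r\otimes\R$,
\[
|f(x,y)|=\Big|\sum_{i\leq e(f)}\frac{t^i}{i!}(\partial_a^if)(x,z)\Big|\ll\mu_1\cdots\mu_d\,R^{d-2r+\sigma e(f)}\leq R^{-\sigma-\eta+\sigma e(f)}.
\]
As $-\sigma-\eta+\sigma\bar e<0$, Proposition \ref{equivariant} shows that this cannot happen for arbitrarily large $R$. The claim is proved.

Lemma \ref{weyl} now gives $|\theta_{R,\xi}(t)|\ll R^{d-r+\sigma/2+\eta/2}=R^{d-\sigma+\eta/2}$. By Lemma \ref{counting}, $|\Delta_Q(R,\xi)|\ll R^{d-\sigma+\eta}$. Finally $r\geq\frac{d-1}3$, so $d-\sigma\leq\frac{7d+2}9$.
\end{proof}

\begin{remark}
The exponent $(7d+2)/9$ is less than $d-2$ for $d\geq11$.
\end{remark}

\section{Examples and applications}\label{sec-app}

\subsection{Explicit generic forms}\label{examples}

Number the pairs $i\leq j$ by integers $\nu(i,j)$ running from $1$ to $M=\frac12d(d+1)$. Let $B=D+1$ and put
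\[
a_{ii}=2d\cdot2^{B^{-\nu(i,i)}},\qquad a_{ij}=a_{ji}=2^{B^{-\nu(i,j)}}\quad(i<j).
\]
This matrix $A$ is strictly diagonally dominant, hence positive definite. The number $\vartheta=2^{B^{-M}}$ has degree $B^M$ by Eisenstein's criterion. By uniqueness of expansions in base $B$, the monomials of degree at most $D$ in the $a_{ij}$, $i\leq j$, are non-zero rational multiples of distinct powers $\vartheta^e$, with $0\leq e<B^M$. They are linearly independent over $\Q$, so $A$ is generic algebraic.

The matrix $A_0+sA$ is then generic algebraic for every rational symmetric $A_0$ and every rational $s\neq0$. So Theorem \ref{main} applies to a dense set of ellipsoids, all defined over the field $\Q(\vartheta)$.

\subsection{Gaps between values}

Davenport and Lewis \cite{dl} conjectured that, for a positive definite form in $d\geq5$ variables not proportional to a rational form, the gaps between successive values at integer points tend to zero. This was proved in \cite{bentkus-gotze,gotze}. For the forms considered here, the rate of decay has an exponent proportional to the dimension.

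\begin{corollary}[Values in short intervals]
Let $Q$ be a generic algebraic positive definite form in $d\geq9$ variables. There is $C>0$ such that, for all large $s$, the interval
\[
\big[\,s,\ s+Cs^{1-\frac d4+\sqrt{d/2}}\,\big]
\]
contains a value of $Q$ at an integer point. For the form of Theorem \ref{diagonal}, the same holds with the exponent $1-\frac{d-1}9+\eta$, for any $\eta>0$.
\end{corollary}

\begin{proof}
Suppose that $|\Delta_Q(R,0)|\ll R^\beta$ with $\beta<d$. If $0<L\leq s$, the shell $\{s<Q\leq s+L\}$ has volume $\gg Ls^{d/2-1}$, and the number of its integer points differs from this volume by $O(s^{\beta/2})$. So the shell contains an integer point when $L=Cs^{1-(d-\beta)/2}$ and $C$ is large. Now apply Theorems \ref{main} and \ref{diagonal}.
\end{proof}

No form admits an exponent below $1-\frac d2$, since $Q$ takes $O(s^{d/2})$ values up to $2s$. The numbers $4\pi^2Q(x)$, $x\in\Z^d$, are the Laplace eigenvalues of the torus $\R^d/\Z^d$ with the flat metric $A^{-1}$. So Theorem \ref{main} bounds the remainder in Weyl's law for this torus, and the corollary bounds the gaps in its spectrum.

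\subsection{The range of cancellation}

Theorem \ref{theta} improves on the trivial bound as long as $\sigma<d^2/16$. This range has the right order of magnitude. Indeed, let $Q$ be any positive definite form, and fix a small $\rho>0$. By Dirichlet's theorem there is a positive even integer $t\ll R^{d(d+1)}$ such that all the numbers $ta_{ij}/2$ lie within $\rho R^{-2}$ of integers. Then $|e^{\pi itQ(x)}-1|\leq2\pi d\rho\,|x|^2R^{-2}$ for all $x\in\Z^d$. If $\rho$ is small enough in terms of $Q$, summing over $x$ gives
\[
|\theta_{R,0}(t)|\geq\tfrac12\theta_{R,0}(0)\gg R^d.
\]
So for $\sigma>d(d+1)+2$, no form exhibits cancellation on the whole range $R^{-1}\leq|t|\leq R^{\sigma-2}$.

\end{document}
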